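\documentclass[leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{itheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\n}{\mathfrak n}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fH}{\mathfrak H}
\newcommand{\Nm}{\mathbf N}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\nr}{nr}

\title{\bf On the Mordell--Weil rank in class field towers
of quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\footnotesize {\sc Abstract}: We prove a counterpart for rational
points of the theorem of Golod and Shafarevich. For example, a semistable
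elliptic curve over $\Q$ has infinite rank over the Hilbert class field tower
of every imaginary quadratic field in which sufficiently many primes ramify,
at least one of them being a prime of bad reduction.}

\vskip1cm

\section{Introduction}

New points on an elliptic curve are easy to find if the ground field may be
enlarged at will, but normally one pays for them with ramification. In the
classical towers with unbounded rank, such as the compositum of all quadratic
fields or the anticyclotomic towers (see \cite{CV}), the root discriminants
tend to infinity.

At the other extreme lies the Hilbert class field tower of a number field $k$.
We write $H(k)$ for the Hilbert class field and $k_\infty$ for the union of
the fields $k\subseteq H(k)\subseteq H(H(k))\subseteq\cdots$. Golod and
Shafarevich \cite{GS} showed that $k_\infty|k$ is infinite if $k$ is an
imaginary quadratic field with enough ramified primes. Does an elliptic curve
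have infinite rank over such a tower? For Selmer groups there are several
results. Murty and Ouyang \cite{MO}, Matar \cite{Mt}, and Lim and Murty
\cite{LM} proved that their $p$-ranks are unbounded in suitable $p$-class
field towers. Mazur and Rubin (\cite{MR}, Theorem 2.19) proved, under a sign
condition, that even the corank of the $p^\infty$-Selmer group is unbounded
in an infinite $p$-class field tower of a quadratic field, $p$ odd. To deduce
the existence of points from this, one needs the finiteness of
Tate--Shafarevich groups. As far as we know, there has been no example of a
quadratic field $k$ and an elliptic curve whose rank over $k_\infty$ is
provably infinite. We show that there are many.

\begin{itheorem}\label{main}
Let $E$ be an elliptic curve over $\Q$ of conductor $N$. There is a constant
$c(E)$ such that $E(k_\infty)$ has infinite rank for every imaginary quadratic
field $k$ whose discriminant $D$ satisfies the following conditions.
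\begin{itemize}
\item[$(1)$] $D$ is divisible by a prime of multiplicative reduction and by no
prime of additive reduction.
\item[$(2)$] $D$ has at least $40$ prime divisors which do not divide $6N$.
\item[$(3)$] $|D|\geq c(E)$.
\end{itemize}
More precisely, $k$ has finite unramified $2$-extensions $M$ of arbitrarily
large degree with $\rank E(H(M))\geq [M:k]$.
\end{itheorem}

\noindent{\bf Remark:} Conditions (2) and (3) hold once the number of primes
ramified in $k$ exceeds a bound depending only on $E$. For a semistable curve,
the theorem therefore applies to a set of imaginary quadratic fields of
density $1-\prod_{q|N}q/(q+1)$.

\medskip
Theorem~\ref{main} rests on an inequality between the rank and a relative
class number. Let $F$ be a totally real field of degree $n\geq 2$ and let $E$
be a modular elliptic curve over $F$ of conductor $\n$. We call a totally
imaginary quadratic extension $M|F$ {\em admissible}\/ for $E$ if
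\begin{itemize}
\item[(a)] $\p^2\nmid\n$ for every prime $\p$ which ramifies in $M|F$, and
\item[(b)] either some prime divisor of $\n$ ramifies in $M|F$, or the number
of inert primes dividing $\n$ to an odd power is congruent to $n-1$
modulo~$2$.
\end{itemize}
We denote the class number of a number field $F$ by $h_F$, the absolute value
of its discriminant by $d_F$, and the absolute norm of ideals by $\Nm$.

\begin{itheorem}\label{key}
Let $M|F$ be admissible for $E$. Let $r\geq5$ be a prime number which is
unramified in $F$ and prime to $\n$, and assume that some prime of $F$ above
$r$ does not split in $M$. Then
\[
\frac{h_M}{h_F}\;\leq\; 3^{\,\rank E(H(M))}\cdot d_F^{5/2}\cdot(\Nm\n)^5\cdot
(20\,r^4)^n .
\]
\end{itheorem}

Condition (1) of theorem~\ref{main} is needed only to secure (b) over fields
of even degree. If we start from a tower of odd degree, it can be dropped, and
we obtain a result for all elliptic curves over $\Q$.

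\begin{itheorem}\label{odd}
Let $m$ be the discriminant of a real quadratic field which is unramified
at~$2$ and has an infinite $p$-class field tower for some odd prime $p$. Let
$E$ be an elliptic curve over $\Q$ of conductor $N$, and fix a prime
$r\nmid 6Nm$. Consider the negative fundamental discriminants $d$ prime to $m$
such that $r$ is inert and all prime divisors of $N$ split in $\Q(\sqrt d\,)$.
For all but finitely many of them, $E$ has infinite rank over the Hilbert
class field tower of\/ $\Q(\sqrt{md}\,)$.
\end{itheorem}

\noindent{\bf Remarks:} 1. One can take $m=188184253$. The class group of
$\Q(\sqrt m\,)$ has $3$-rank three \cite{SW}, and so its $3$-class field tower
is infinite (\cite{Sc}, Theorem 4.3). Hence {\em every elliptic curve over
$\Q$ has infinite rank over $k_\infty$ for a positive proportion of all
imaginary quadratic fields $k$.}

\smallskip\noindent
2. In section~\ref{Lfun} we deduce that many twists of the $L$-function of $E$
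by class group characters have a simple zero at the centre.

\bigskip
The points come from CM points on Shimura curves over the layers $F$ of a
totally real class field tower. For a fixed parametrization of $E$ it is well
known that CM points with large Galois orbits have images of infinite order
and give unbounded rank; see Nekov\'a\v r and Schappacher \cite{NS}, Khare and
Rajan \cite{KR}, and Breuer and Im \cite{BI}. In our situation the Shimura
curve changes with $F$, the orbits grow only exponentially in $[F:\Q]$, and we
have no comparable bound for the degree of the parametrization. We avoid the
degree altogether. The number of CM points in a fibre is bounded in terms of
the {\em genus}, by counting zeros of a differential modulo a prime as in
Coleman's work \cite{Co}. The differential is nonzero by a theorem of Raynaud,
which Mazur used for a similar purpose in \cite{Ma}. The remaining ingredient
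is Stark's method \cite{St} for bounding relative class numbers from below.

\section{Fibres of maps to elliptic curves}\label{fibres}

The results of this section hold for arbitrary curves. We use the following
theorem of Raynaud (\cite{BLR}, 7.5, Theorem 4). Let $W$ be a discrete
valuation ring of mixed characteristic $(0,r)$ whose absolute ramification
index is less than $r-1$. Then a short exact sequence of abelian varieties
with good reduction over the fraction field of $W$ extends to a short exact
sequence of abelian schemes over $W$.

\begin{lemma}\label{fibre}
Let $W$ be as above, complete and with algebraically closed residue field. Let
$\mathcal C$ be a smooth proper curve over $W$ with geometrically connected
fibres of genus $g$, and let $C$ be its generic fibre. Let
$\varphi:\Jac(C)\to E'$ be a surjection onto an elliptic curve, with connected
kernel. Let $Z$ be a finite set of geometric points of $C$ such that
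$\varphi([z]-[z'])=0$ for all $z,z'\in Z$, and let $\bar Z$ be its image in
the special fibre. Then
\[
\#Z\;\leq\;\#\bar Z+2g-2 .
\]
\end{lemma}

\begin{proof}
By Raynaud's theorem, $\varphi$ extends to a smooth homomorphism of abelian
schemes $\mathcal J\to\mathcal E'$, where $\mathcal J$ is the relative
Jacobian of $\mathcal C$. By Hensel's lemma, $\mathcal C$ has a section. It
defines a morphism $\mathcal C\to\mathcal J$, and we let
$f:\mathcal C\to\mathcal E'$ be the composite. A nonzero invariant
differential on the special fibre of $\mathcal E'$ pulls back to a nonzero
invariant differential on that of $\mathcal J$, and therefore to a nonzero
differential on that of $\mathcal C$. Thus the special fibre $\bar f$ of $f$
is nonconstant and separable. If $e_P$ denotes its ramification index at $P$,
the Hurwitz formula gives
\[
\sum_P(e_P-1)\leq 2g-2 .
\]
After a finite extension of $W$, the elements of $Z$ are distinct sections of
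$\mathcal C$, all mapping to the same section $y$ of $\mathcal E'$. Hence
$f^*(y)\geq\sum_{z\in Z}z$ as relative effective divisors. Restricting to the
special fibre, we see that at most $e_P$ elements of $Z$ reduce to a given
point $P$. So $\#Z\leq\sum_{P\in\bar Z}e_P\leq\#\bar Z+2g-2$.
\end{proof}

\begin{lemma}\label{mink}
A finite abelian group which acts faithfully on a $\Q$-vector space of
dimension $\rho$ has order at most $3^\rho$.
\end{lemma}

\begin{proof}
The space is a direct sum of fields $\Q(\zeta_a)$, on each of which the group
acts through the $a$-th roots of unity. These are pairwise incongruent modulo
$3\Z[\zeta_a]$, and so $a\leq 3^{[\Q(\zeta_a):\Q]}$.
\end{proof}

\begin{proposition}\label{orbit}
Let $C$ be a smooth, projective, geometrically connected curve of genus $g$
over a number field $F_1$, and let $\varphi:\Jac(C)\to E$ be a nonzero
homomorphism to an elliptic curve over $F_1$. Let $x$ be an algebraic point of
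$C$ such that $L=F_1(x)$ is abelian over $F_1$. Let $\fP$ be a prime of $L$
above $r$ whose absolute ramification index is less than $r-1$, and assume
that $C$ has good reduction at the prime of $F_1$ below $\fP$. Let $\rho$ be
the dimension of the subspace $V\subseteq E(L)\otimes\Q$ spanned by the points
$\varphi([\sigma x]-[x])$, $\sigma\in G(L|F_1)$. Then
\[
[L:F_1]\;\leq\;20\,g\,(\Nm\fP)^2\cdot 3^\rho .
\]
\end{proposition}

\begin{proof}
Put $v(\sigma)=\varphi([\sigma x]-[x])\in V$. We have
$v(\tau\sigma)=\tau v(\sigma)+v(\tau)$, so $V$ is stable under $G(L|F_1)$. Let
$U$ be the kernel of the action on $V$. By lemma~\ref{mink}, its index is at
most $3^\rho$. The restriction of $v$ to $U$ is a homomorphism from a finite
group to a $\Q$-vector space, hence zero.

Write $\varphi$ as a surjection $\varphi':\Jac(C)\to E'$ with connected kernel
followed by an isogeny $E'\to E$, both defined over $F_1$. By the above, we
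obtain a map
\begin{equation}\label{tors}
U\longrightarrow E'(L)_{\rm tors},\qquad
\sigma\longmapsto\varphi'([\sigma x]-[x]).
\end{equation}
Put $Q=\Nm\fP$. Being a quotient of $\Jac(C)$, the curve $E'$ has good
reduction at $\fP$. The assumption on the ramification index implies that
reduction modulo $\fP$ is injective on $E'(L)_{\rm tors}$ (\cite{Si}, IV.6.1
and VII.3). So this group has at most $(1+\sqrt Q\,)^2\leq 4Q$ elements.

Now let $\sigma$ run through one fibre of (\ref{tors}). The points $\sigma x$
are distinct. They form a set $Z$ to which lemma~\ref{fibre} applies, with $W$
the valuation ring of the completed maximal unramified extension of the
completion of $F_1$ below $\fP$. Since they are $L$-rational, their reductions
are rational over the field with $Q$ elements. Using the Weil bound and
$g\geq1$, we get
\[
\#Z\leq (Q+1+2g\sqrt Q\,)+2g-2\leq 5gQ .
\]
Therefore $\#U\leq 20gQ^2$.
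\end{proof}

\section{Proof of theorem~\ref{key}}\label{shim}

Let $\pi$ be the cuspidal automorphic representation of ${\rm GL}_2$ over $F$
attached to $E$. It has parallel weight~$2$, trivial central character and
conductor $\n$. A hat will denote tensor product with $\widehat\Z$.

We begin by choosing a quaternion algebra. Let $\Sigma$ be the set of primes
of $F$ which are inert in $M$ and divide $\n$ to an odd power. If
$\#\Sigma+n-1$ is odd, we add to $\Sigma$ one prime divisor of $\n$ which
ramifies in $M$; such a prime exists by (b). Fix a real place $\tau$ of $F$,
and let $B$ be the quaternion algebra over $F$ ramified exactly at $\Sigma$
and at the real places other than $\tau$. None of these places splits in $M$,
so we may fix an embedding $M\subset B$. For $\p\in\Sigma$ the conductor
exponent of $\pi_\p$ is odd. A principal series representation with trivial
central character has even conductor exponent, so $\pi_\p$ is square
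integrable. Hence $\pi$ has a Jacquet--Langlands transfer $\pi'$ to
$B^\times$.

\begin{lemma}\label{order}
There are orders $\cO_M\subset R\subseteq\cO_B$ in $B$, with $\cO_B$ maximal,
such that $\n\cO_B\subseteq R$, the reduced norm maps $\widehat R^\times$ onto
$\widehat\cO_F^\times$, and $\widehat R^\times$ fixes a nonzero vector of
$\pi'$.
\end{lemma}

\begin{proof}
We start with a maximal order containing $\cO_M$ and modify it at each prime
$\p\,|\,\n$. Let $a$ be the exponent of $\p$ in $\n$.
\begin{itemize}
\item[-] If $\p$ splits in $M$, we identify $M_\p$ with the diagonal matrices
and let $R_\p$ be the standard Eichler order of level $\p^a$. The new vector
is fixed by $R_\p^\times$.
\item[-] If $\p$ is inert, then $B_\p$ is a division algebra exactly when $a$
is odd. We put $R_\p=\cO_{M,\p}+\p^{\lfloor a/2\rfloor}\cO_{B,\p}$, where
$\cO_{B,\p}$ is the maximal order containing $\cO_{M,\p}$. This order has
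reduced discriminant $\p^a$, and by a result of Gross its unit group fixes a
nonzero vector of $\pi'_\p$ (\cite{Gr}, \S6; these are also the orders used in
\cite{Zh}).
\item[-] If $\p$ ramifies in $M$, then $a=1$ by (a), and $\pi_\p$ is an
unramified twist of the Steinberg representation. For $\p\in\Sigma$, the
representation $\pi'_\p$ is an unramified character, and we let $R_\p$ be the
maximal order. For $\p\notin\Sigma$, we identify $B_\p$ with
${\rm End}_{F_\p}(M_\p)$ and let $R_\p$ be the stabilizer of the chain of
fractional ideals of $M_\p$. This is an Eichler order of level $\p$ containing
$\cO_{M,\p}$.
\end{itemize}
In each case $R_\p$ lies between $\p^a\cO_{B,\p}$ and $\cO_{B,\p}$ for some
maximal order $\cO_{B,\p}$. At every prime, $R_\p$ is a maximal or Eichler
order, or contains the integers of the unramified quadratic extension of
$F_\p$. This gives the assertion on norms.
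\end{proof}

Let $X$ be the Shimura curve over $F$ whose complex points at $\tau$ are
\[
X(\C)=B^\times\backslash\big((\C\smallsetminus\R)\times\widehat B^\times/
\widehat F^\times\widehat R^\times\big).
\]
It is projective because $n\geq2$. We need the following standard facts (see
\cite{CV}, \S3, \cite{Zh} or \cite{YZZ}, chap.~3).
\begin{itemize}
\item[(S1)] The absolute Galois group of $F$ permutes the geometric components
of $X$ transitively. They are indexed by
$F_+^\times\backslash\widehat F^\times/\widehat F^{\times2}
\nr(\widehat R^\times)$, which by lemma~\ref{order} is a quotient of the
narrow class group of $F$.
\item[(S2)] $X$ has good reduction at every prime not dividing $\n$
(\cite{C1}).
\item[(S3)] Let $z_0$ be the fixed point of $M^\times$ in the upper half plane
$\fH$, and let $x=[z_0,1]\in X(\C)$. By Shimura's reciprocity law, $x$ is
algebraic, and $L=M(x)$ is the class field of $M$ with group
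\[
\widehat M^\times/M^\times\widehat F^\times
(\widehat M^\times\cap\widehat R^\times)
=\Cl(M)/{\rm im}\,\Cl(F).
\]
In particular, $L\subseteq H(M)$ and $[L:M]\geq h_M/h_F$.
\item[(S4)] Since $\pi'$ has a vector fixed by
$\widehat F^\times\widehat R^\times$, the rational Tate module of $E$ occurs
in that of $\Jac(X)$ (\cite{C2}). By Faltings' theorem \cite{Fa}, there is a
nonzero homomorphism $\varphi:\Jac(X)\to E$ over $F$.
\end{itemize}

Let $C$ be the geometric component containing $x$, and let $F_1\subseteq L$ be
its field of definition over $M$. As the components are conjugate over $F$,
the restriction of $\varphi$ to $\Jac(C)$ is nonzero. We estimate the
quantities which enter proposition~\ref{orbit}.

\smallskip\noindent{\em The field $F_1$.}
Every ideal class of $F$ contains an integral ideal of norm at most
$d_F^{1/2}$, and there are at most $\zeta_F(2)\,d_F\leq 2^nd_F$ such ideals.
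By (S1),
\begin{equation}\label{comp}
[F_1:M]\leq 2^nh_F\leq 4^nd_F .
\end{equation}

\smallskip\noindent{\em The genus.}
Let $R^1\subseteq\cO_B^1$ be the groups of elements of reduced norm~$1$. The
volume formula (\cite{Vo}, \S39.1) states that
\[
\frac{{\rm area}(\cO_B^1\backslash\fH)}{2\pi}
=\frac{4\,\zeta_F(2)\,d_F^{3/2}}{(4\pi^2)^n}\prod_{\p\in\Sigma}(\Nm\p-1).
\]
The right hand side is at most $4\cdot24^{-n}d_F^{3/2}\,\Nm\n$. Since
$\n\cO_B\subseteq R$, the index of $R^1$ in $\cO_B^1$ is at most
$\#(\cO_B/\n\cO_B)=(\Nm\n)^4$. The Riemann surface $C(\C)$ is a quotient of
$R^1\backslash\fH$. By the Gauss--Bonnet formula, its genus $g$ satisfies
$2g-2\leq4\cdot24^{-n}d_F^{3/2}(\Nm\n)^5$, and so
\begin{equation}\label{genus}
g\leq d_F^{3/2}(\Nm\n)^5 .
\end{equation}

\smallskip\noindent{\em The prime $\fP$.}
Let $\mathfrak r$ be a prime of $F$ above $r$ which does not split in $M$, let
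$\mathfrak R$ be the prime of $M$ above it, and let $\fP$ be a prime of $L$
above $\mathfrak R$. Since $L|M$ is unramified, the absolute ramification
index of $\fP$ is at most $2<r-1$. If $\mathfrak r$ is inert in $M$, the class
of $\mathfrak R$ in $\Cl(M)/{\rm im}\,\Cl(F)$ is trivial. If $\mathfrak r$ is
ramified, this class has order at most~$2$. In both cases (S3) gives
\begin{equation}\label{res}
\Nm\fP\leq(\Nm\mathfrak r)^2\leq r^{2n}.
\end{equation}
By (S2), $C$ has good reduction at the prime of $F_1$ below $\fP$.

\smallskip
Proposition~\ref{orbit} and (\ref{comp})--(\ref{res}) now yield
\begin{equation}\label{final}
\frac{h_M}{h_F}\leq[L:F_1]\,[F_1:M]\leq
3^\rho\cdot20\cdot4^n\,d_F^{5/2}\,(\Nm\n)^5\,r^{4n}.
\end{equation}
We have $\rho\leq\rank E(H(M))$, and $20\cdot4^n\leq20^n$ for $n\geq2$. This
proves theorem~\ref{key}.

\section{Proofs of theorems \ref{main} and \ref{odd}}\label{rest}

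We first need a lower bound for relative class numbers. The argument is
Stark's \cite{St}. We include it because our fields need not be normal.

\begin{lemma}\label{stark}
There is an absolute constant $c>0$ with the following property. Let $M$ run
through a sequence of CM fields whose degrees $2n$ tend to infinity, and let
$F$ denote the maximal totally real subfield of $M$. Assume that each $M$ has
index at most $2$ in a normal number field $\widetilde M$, and that the root
discriminants of the fields $\widetilde M$ are bounded. Then, for large $n$,
\[
h_M/h_F\geq c^n\,d_M^{1/2}/d_F .
\]
\end{lemma}

\begin{proof}
Let $\kappa_K$ be the residue at $s=1$ of the zeta function of a number field
$K$ of degree $\nu$. By Hecke's integral formula (\cite{La}, chap.~XVI,
\S\S1,\,2), there is an absolute constant $c_1>1$ such that
\[
\kappa_K\leq c_1^{\nu}\,d_K^{1/2}
\qquad\hbox{and}\qquad
\kappa_K\geq c_1^{-\nu}(1-s)\,d_K^{(s-1)/2},
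\]
the second inequality being valid for every $s\in[\frac12,1)$ with
$\zeta_K(s)\leq0$.

Put $s=1-1/(4\log d_{\widetilde M})$. By \cite{St}, Lemma 3 and Theorem 3, a
zero of $\zeta_{\widetilde M}$ in $[s,1)$ is a zero of the zeta function of a
quadratic subfield of $\widetilde M$. As the root discriminants are bounded,
only finitely many quadratic fields occur in the whole sequence. Since $s$
tends to $1$, there is no such zero for large $n$. The quotient
$\zeta_{\widetilde M}/\zeta_M$ is entire, so $\zeta_M$ has no zero in $[s,1)$
either, and hence $\zeta_M(s)<0$. Furthermore, $d_M^{(s-1)/2}\geq e^{-1/8}$
and $(1-s)^{-1}=O(n)$. It follows that $\kappa_M\geq(2c_1^2)^{-n}$ for large
$n$.

The regulator of $M$ is at most $2^{n-1}$ times that of $F$. So the class
number formula gives
\[
\frac{h_M}{h_F}\geq(2\pi)^{-n}\,\frac{\kappa_M}{\kappa_F}
\Big(\frac{d_M}{d_F}\Big)^{1/2}\geq(4\pi c_1^3)^{-n}\,\frac{d_M^{1/2}}{d_F}.
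\qedhere
\]
\end{proof}

Put $c_0=(60/c)^2$. Both theorems will be deduced from the next proposition.

\begin{proposition}\label{tower}
Let $E$ be an elliptic curve over $\Q$ of conductor $N$. Let $m>1$ and $d<0$
be coprime fundamental discriminants, $m$ odd, and let $r\nmid6Nm$ be a prime
such that
\[
|d|\geq c_0\,m^{5/2}N^{10}r^8 .
\]
Let $F$ run through a sequence of totally real fields whose degrees $n$ tend
to infinity, and put $M=F(\sqrt d\,)$. Assume that
\begin{itemize}
\item[\rm(i)] $\widetilde F=F(\sqrt m\,)$ is unramified over $\Q(\sqrt m\,)$
and is a solvable Galois extension of\/ $\Q$,
\item[\rm(ii)] $M|F$ satisfies conditions {\rm(a)} and {\rm(b)} for the
conductor of $E$ over $F$,
\item[\rm(iii)] some prime of $F$ above $r$ does not split in $M$.
\end{itemize}
Then $H(M)$ is contained in the Hilbert class field tower of
$k=\Q(\sqrt{md}\,)$, and $\rank E(H(M))\geq n$ for large $n$.
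\end{proposition}

\begin{proof}
The field $\widetilde M=\widetilde F(\sqrt d\,)$ is a solvable Galois
extension of $\Q$. It is unramified over $\Q(\sqrt m,\sqrt d\,)$, which is
unramified over $k$. Hence $\widetilde M\subseteq k_\infty$, and so
$H(M)\subseteq H(\widetilde M)\subseteq k_\infty$. Moreover, the root
discriminant of $\widetilde M$ is that of $k$, and lemma~\ref{stark} applies.

Next we check that $E$ is modular over $F$. It is modular over $\Q$
(\cite{BCDT}). Its $\ell$-adic representation remains absolutely irreducible
over every totally real field. By repeated cyclic base change \cite{Ll}, $E$
is therefore modular over $\widetilde F$. If $F\neq\widetilde F$, the
resulting automorphic representation is invariant under $G(\widetilde F|F)$
and descends to $F$ (loc.\ cit.). The Galois representation of a descent
agrees with that of $E$ over $\widetilde F$. So it agrees with it over $F$
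after a possible twist by the quadratic character of $\widetilde F|F$.

The extension $F|\Q$ is tamely ramified, and so the conductor $\n$ of $E$ over
$F$ divides $N\cO_F$. Thus $\Nm\n\leq N^n$. We also have $d_F\leq m^{n/2}$,
and $d_M=d_F^2|d|^n$ because $d$ is prime to $d_F$. For large $n$,
theorem~\ref{key} and lemma~\ref{stark} give
\[
3^{\,\rank E(H(M))}\geq
\Big(\frac{c\,|d|^{1/2}}{20\,m^{5/4}N^5r^4}\Big)^n\geq3^n .
\qedhere
\]
\end{proof}

\bigskip
We now prove theorem~\ref{main}, with $c(E)=(c_0N^{10})^{80}$. Let
$p_1<p_2<\cdots$ be the prime divisors of $D$ which do not divide $6N$, and
put $r=p_1$. Let $m$ be the product $p_2\cdots p_{10}$ if this is congruent to
$1$ modulo~$4$. Otherwise, let $m$ be this product with one factor congruent
to $3$ modulo~$4$ omitted. Then $m$ and $d=D/m$ are coprime fundamental
discriminants, and $d<0$.

Since $m$ has at least eight prime divisors, genus theory shows that the
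$2$-rank of the ordinary class group of $\Q(\sqrt m\,)$ is at least
$6>2+2\sqrt3$. By the Golod--Shafarevich criterion (see \cite{Ro}), the
$2$-class field tower of $\Q(\sqrt m\,)$, in which the real places are
required to stay real, is infinite. Let $F$ run through its layers. They are
totally real Galois $2$-extensions of $\Q$, so (i) holds. The field
$M=F(\sqrt d\,)$ is an unramified $2$-extension of $k$ of degree $n=[F:\Q]$.

The primes of $F$ which ramify in $M$ are those dividing $d$. Among them are
the primes above $r$, which gives (iii). By condition (1), $E$ has good or
multiplicative reduction at each of them. Since $m$ is prime to $N$, the
reduction is multiplicative at one of them at least. This gives (ii).

It remains to check the size of $d$. Put $P=p_1\cdots p_{10}$. Then
$r\leq P^{1/10}$ and $mr\leq P$, and condition (2) implies $P\leq|D|^{1/4}$.
Therefore
\[
m^{7/2}r^8=(mr)^{7/2}\,r^{9/2}\leq P^{79/20}\leq|D|^{79/80}.
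\]
By condition (3), we obtain $|D|\geq c_0N^{10}m^{7/2}r^8$, which is the
inequality required in proposition~\ref{tower}. This proves
theorem~\ref{main}.

\bigskip
Finally, we prove theorem~\ref{odd}. Let $\widetilde F$ run through the layers
of the $p$-class field tower of $\Q(\sqrt m\,)$. Each of them is a totally
real Galois extension of $\Q$ whose degree is twice a power of $p$. Let $F$ be
the fixed field of a $2$-Sylow subgroup of $G(\widetilde F|\Q)$. Then
$n=[F:\Q]$ is odd and $\widetilde F=F(\sqrt m\,)$, so (i) holds. All primes
dividing $N$ split in $M=F(\sqrt d\,)$ and $n-1$ is even, so (ii) holds. Since
$n$ is odd, some prime of $F$ above $r$ has odd residue degree. This prime is
inert in $M$, which is (iii). Hence proposition~\ref{tower} applies as soon as
$|d|\geq c_0m^{5/2}N^{10}r^8$, and theorem~\ref{odd} follows.

\section{Relation to $L$-functions}\label{Lfun}

We have not used any information on the $L$-function of $E$. The
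Gross--Zagier formula can therefore be read backwards, and gives a
nonvanishing result for fields of growing degree and bounded root
discriminant.

\begin{theorem}
In the situation of proposition~\ref{tower}, and for large $n$, there are at
least $n$ characters $\chi$ of\/ $\Cl(M)/{\rm im}\,\Cl(F)$ such that
$L(E/M,\chi,s)$ has a simple zero at $s=1$.
\end{theorem}

\begin{proof}
We keep the notation of section~\ref{shim}. If we use (\ref{final}) in place
of theorem~\ref{key}, the proof of proposition~\ref{tower} shows that the
space $V$ of proposition~\ref{orbit} has dimension $\rho\geq n$. Let $\xi$ be
the Hodge class of $C$, normalized to have degree one, and put
$y=\varphi([x]-\xi)\in E(L)\otimes\Q$. Then $V$ is contained in the
$G(L|M)$-module generated by $y$. After extension of scalars to $\C$, each
character occurs at most once in this module. So at least $n$ of the
eigencomponents $y_\chi$ are nonzero.

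By the formula of Yuan, Zhang and Zhang (\cite{YZZ}, Theorem 1.2), the
N\'eron--Tate height of $y_\chi$ is the product of $L'(E/M,\chi,1)$, a nonzero
constant and certain local toric integrals. If $y_\chi\neq0$, all these
factors are nonzero. By the theorem of Tunnell and Saito (loc.\ cit.,
Theorem 1.3), the nonvanishing of the local integrals forces the sign of the
functional equation to be $-1$. Hence the order of vanishing is exactly one.
\end{proof}

\section{Closing Remarks}

\underline{1. {\em $p$-class field towers}}

\medskip\noindent
The results on Selmer groups quoted in the introduction concern $p$-class
field towers, and we do not prove that the rank is infinite over these smaller
fields. The points of theorem~\ref{main} lie in an abelian unramified
extension of the $2$-class field tower of $k$. To descend to the $2$-tower,
one would have to take traces over the odd part of $\Cl(M)$, and
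lemma~\ref{fibre} says nothing about such sums.

\bigskip\noindent
\underline{2. {\em The condition on the bad primes}}

\medskip\noindent
Suppose that $N$ is prime to $D$, and let $F$ and $M=F(\sqrt d\,)$ be as in
the proof of theorem~\ref{main}. The quadratic character of $M|F$ takes the
value $\big(\frac dN\big)^n=1$ on $\n=N\cO_F$, because $n$ is even. So
condition (b) fails, and there are no suitable CM points. We do not know
whether the imaginary quadratic fields $k$ for which a given curve has infinite
rank over $k_\infty$ form a set of density one.

\bigskip\noindent
\underline{3. {\em Totally real towers}}

\medskip\noindent
The construction uses the complex places of $M$ in an essential way. It gives
no information on the rank of $E$ over the totally real fields $F$ themselves,
and so the analogue of theorem~\ref{main} for real quadratic fields remains
open.

\end{document}
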